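\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Gg}{{\mathcal G}}
\newcommand{\Ss}{{\mathcal S}}
\newcommand{\Ww}{{\mathcal W}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\id}{{\rm id}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}
\newcommand{\om}{\omega}

\begin{document}

\title{Quasimorphisms on Hamiltonian groups of surfaces of infinite area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ham(\Si,\om)$ be the group of compactly supported Hamiltonian diffeomorphisms of a connected surface. We show that its space of homogeneous quasimorphisms is infinite dimensional modulo homomorphisms, unless $(\Si,\om)$ is the plane of infinite area. The main new case is the cylinder $T^*S^1$. More precisely, to every essential annulus in $\Si$ we attach a sequence of quasimorphisms of defect at most $18$, whatever the area and topology of $\Si$. They give lower bounds on commutator length that are independent of the ambient surface. The proofs use plane topology, an area argument and a counting construction.
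\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of results}

This paper is concerned with the algebraic structure of the group $\Ham(\Si,\om)$ of a connected surface without boundary that carries an area form $\om$.\footnote{This group is formed by the time-one maps of compactly supported Hamiltonians $H\colon[0,1]\times\Si\to\R$.} A function $\phi\colon G\to\R$ on a group is a \emph{quasimorphism} if its \emph{defect}
$$
\sup_{f,g\in G}|\phi(fg)-\phi(f)-\phi(g)|
$$
is finite. It is \emph{homogeneous} if $\phi(f^n)=n\phi(f)$ for all $n\in\Z$. We write $Q(G)$ for the space of homogeneous quasimorphisms modulo homomorphisms. By Bavard \cite{Bav}, $Q(G)\neq0$ exactly when the commutator length of $f^n$ grows linearly for some $f\in[G,G]$. It is a basic problem to decide which Hamiltonian groups have this property; see the survey \cite{En}.

When the area is finite, much is known. Gambaudo and Ghys \cite{GG} showed that $Q(\Ham)$ is infinite dimensional for the disc and for all closed oriented surfaces, by averaging invariants of braids. Entov and Polterovich \cite{EP} used Floer theory to construct quasimorphisms for the sphere, the disc and the annulus. In both constructions the bound on the defect grows with the total area.

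When the area is infinite, quasimorphisms can disappear altogether. Kotschick \cite{Ko} observed that $Q(\Ham(\R^{2n}))=0$, because each compact set has arbitrarily many disjoint copies. On cotangent bundles, Monzner, Vichery and Zapolsky \cite{MVZ} obtained only \emph{partial} quasimorphisms, whose error term is controlled by a fragmentation norm. Bowden, Hensel and Webb \cite{BHW} found quasimorphisms on diffeomorphism groups of surfaces of positive genus that make no use of area. No such method can work for the annulus, since its group of compactly supported isotopically trivial diffeomorphisms is uniformly perfect \cite{BIP}.

The cylinder $T^*S^1$ thus lies between the two kinds of behaviour. It has too little topology for the methods of \cite{BHW} and too much area for those of \cite{GG,EP}, while its zero section cannot be displaced. As far as we know, it was open whether $Q(\Ham(T^*S^1))$ is zero. We settle this case, and with it the problem in dimension two.

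\begin{theorem}\label{thm:main}
Let $(\Si,\om)$ be a connected surface without boundary. If $\Si$ is a plane of infinite area then $Q(\Ham(\Si,\om))=0$. In all other cases, and in particular for $\Si=T^*S^1$, the space $Q(\Ham(\Si,\om))$ is infinite dimensional.
\end{theorem}

The simply connected cases are due to Kotschick and Gambaudo--Ghys. We treat all the others by one argument, which runs as follows. Fix an annulus $Y$ of area one in the cylinder. For each Hamiltonian diffeomorphism $g$, we measure how much a line joining the two ends twists while it first crosses $gY$. Conservation of area prevents the twists in $gY$ and $hY$ from varying independently, unless these annuli are close in measure (Proposition~\ref{prop:first}). We then count the occurrences of a fixed pattern of large twists.

Several of the ideas have models in geometric group theory. Our twist functions are analogues of the annular projections of Masur and Minsky \cite{MM}, and Proposition~\ref{prop:first} is an analogue of Behrstock's inequality \cite{Be}. The principle that a family of pairwise overlapping subsurfaces gives rise to quasimorphisms is due to Bestvina, Bromberg and Fujiwara \cite{BBF}. The counting construction goes back to Brooks \cite{Br}. The form used here is close to the count of nested half spaces in \cite{FFT}, and to the chains of thickened walls in \cite{PSZ}. We also mention that Jia and Webb \cite{JW} have used area constraints on curves to obtain quasimorphisms in the case of the sphere. None of the results of these papers is needed below.

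\subsection{Essential annuli}

We call an open annulus $U\subset\Si$ \emph{essential} if its core circle is not contractible in $\Si$. Theorem~\ref{thm:main} follows from a more precise statement.

\begin{theorem}\label{thm:ann}
Let $(U,\om)$ be an open annulus. There are elements $f_1,f_2,\dots$ in the commutator subgroup of $\Ham(U,\om)$ with the following property. Whenever $(U,\om)$ is an essential annulus in a connected surface $(\Si,\om)$, there are homogeneous quasimorphisms $\phi_1,\phi_2,\dots$ on $\Ham(\Si,\om)$, of defect at most $18$, such that:

{\rm(i)} $\phi_m(f_m)\ge\frac12$, and $\phi_m(f_l)=0$ for $l<m$;

{\rm(ii)} $\phi_m(f)=0$ if $f$ is generated by a Hamiltonian that vanishes on $U$;

{\rm(iii)} the $\phi_m$ are linearly independent in $Q(\Ham(\Si,\om))$.
\end{theorem}

\begin{cor}\label{cor:cl}
Let $U$ be a bounded essential annulus in $T^*S^1$, let $f:=f_1$ and let $n\ge1$.

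{\rm(i)} If $U$ is embedded as an essential annulus in any $(\Si,\om)$, then $f^n$ is not a product of fewer than $n/72$ commutators in $\Ham(\Si,\om)$.

{\rm(ii)} In $\Ham(T^*S^1)$, the element $f^n$ is not a product of fewer than $n/36$ elements generated by Hamiltonians supported in embedded closed discs. There is no restriction on the areas of these discs.
\end{cor}

\begin{rmk}\label{rmk:intro}
(i) The word ``essential'' cannot be omitted. If $U$ is embedded in $\R^2$, then the commutator length of $f^n$ grows sublinearly by Kotschick's result.

(ii) On $\Ham(T^*S^1)$ the quasimorphisms $\phi_m$ are continuous in the $C^0$--topology. This is shown at the end of Section~\ref{S:proofs}.

(iii) The $\phi_m$ are not invariant under conjugation by the translations of $T^*S^1$ along the fibers. By the argument given for the plane in Section~\ref{S:proofs}, a homogeneous quasimorphism with this invariance is a homomorphism.
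\end{rmk}

We shall use the following standard facts, for which see \cite[Ch.~2]{Ca}. If $\psi$ is a quasimorphism of defect at most $C$, then $\phi(g):=\lim\psi(g^n)/n$ is homogeneous, has defect at most $2C$, and satisfies $|\phi-\psi|\le C$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements. Its defect equals $\sup|\phi([a,b])|$.

\section{Counting walls}\label{S:walls}

In this section $G$ is any group acting on a set $\Ss$. A \emph{wall} is an ordered pair $w=(w^-,w^+)$ of disjoint subsets of $\Ss$. Their union need not be all of $\Ss$. We fix a $G$--invariant family $\Ww$ of walls.

A \emph{chain} is a finite sequence $w_1,\dots,w_n$ in $\Ww$ such that
\begin{equation}\label{eq:chain}
w_i^+\cup w_{i+1}^-=\Ss\qquad\text{for }1\le i<n.
\end{equation}
This implies that $w_i^-\subset w_{i+1}^-$ and $w_i^+\supset w_{i+1}^+$. For $X,Z\subset\Ss$, let $N(X,Z)\in[0,\infty]$ be the supremum of the lengths of the chains with $X\subset w_i^-$ and $Z\subset w_i^+$ for all $i$. The empty chain is allowed, and we identify points with one element sets.

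Fix a base point $o\in\Ss$, and consider the following assumptions.\medskip

{\bf(W1)} For any $v,w\in\Ww$, one of the four sets $w^\pm\cap v^\pm$ is empty.

{\bf(W2)} $N(o,go)<\infty$ for all $g\in G$.

\begin{lemma}\label{le:split}
For all $x,y,z\in\Ss$ we have
\begin{equation}\label{eq:upper}
N(x,y)\le N(x,\{y,z\})+N(\{x,z\},y)+1\le N(x,z)+N(z,y)+1.
\end{equation}
If {\rm(W1)} holds then also
\begin{equation}\label{eq:lower}
N(x,y)\ge N(x,\{y,z\})+N(\{x,z\},y)-2.
\end{equation}
\end{lemma}

\begin{proof}
Take a chain $w_1,\dots,w_n$ with $x\in w_i^-$ and $y\in w_i^+$. The indices with $z\in w_i^+$ form an initial segment $1,\dots,k$, which may be empty. By \eqref{eq:chain}, $z\in w_i^-$ for all $i\ge k+2$. This proves the first inequality in \eqref{eq:upper}, and the second is clear.

To prove \eqref{eq:lower}, take a chain $w_1,\dots,w_m$ with $x\in w_i^-$ and $y,z\in w_i^+$, and a chain $v_1,\dots,v_n$ with $x,z\in v_j^-$ and $y\in v_j^+$. We must show that $N(x,y)\ge m+n-2$. Since $N(x,y)\ge\max(m,n)$, we may assume that $m,n\ge2$. Now
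$$
x\in w_m^-\cap v_1^-,\qquad z\in w_m^+\cap v_1^-,\qquad y\in w_m^+\cap v_1^+,
$$
and so $w_m^-\cap v_1^+=\emptyset$ by (W1). A point outside $w_{m-1}^+$ lies in $w_m^-$, hence outside $v_1^+$, and hence in $v_2^-$. Therefore $w_1,\dots,w_{m-1},v_2,\dots,v_n$ is a chain.
\end{proof}

\begin{prop}\label{prop:count}
If {\rm(W1)} and {\rm(W2)} hold, then
$$
\psi(g):=N(o,go)-N(go,o)
$$
is a quasimorphism on $G$ of defect at most $9$.
\end{prop}

\begin{proof}
By invariance, $N$ is finite on pairs of points in the orbit of $o$. Put $x_1=o$, $x_2=go$ and $x_3=gho$. For $\{i,j,k\}=\{1,2,3\}$ let
$$
a_i:=N(x_i,\{x_j,x_k\}),\qquad b_i:=N(\{x_j,x_k\},x_i).
$$
By Lemma~\ref{le:split}, $N(x_i,x_j)=a_i+b_j+\varepsilon_{ij}$ with $-2\le\varepsilon_{ij}\le1$. Taking indices modulo $3$, we have
$$
\psi(g)+\psi(h)-\psi(gh)=\sum_{i=1}^3\bigl(N(x_i,x_{i+1})-N(x_{i+1},x_i)\bigr).
$$
The terms $a_i$ and $b_i$ cancel, and what remains has absolute value at most $9$.
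\end{proof}

\section{Twisting in an annulus}\label{S:twist}

In this section and the next, $A:=\R/\Z\times\R$ has coordinates $(\theta,p)$. It carries any area form that equals $d\theta\wedge dp$ on $V:=\{|p|<10\}$. We denote area by $|\cdot|$, and set
$$
Y:=\{0\le p\le1\},\qquad D:=\{p\le1\}.
$$
Because we shall pass to covering spaces, we work with the group $\Gg$ of time-one maps of \emph{all} Hamiltonian isotopies of $A$, with no condition on the support.

\subsection{Loops and area}

\begin{lemma}\label{le:cut}
Every $g\in\Gg$ can be written as $g=g_cg_+g_-$, where $g_c\in\Ham(A)$, the element $g_+\in\Gg$ is the identity on $\{p\le2\}$, and $g_-\in\Gg$ is the identity on $\{p\ge-1\}$. If $g$ is generated by a Hamiltonian that vanishes on $V$, we may take $g_c=\id$.
\end{lemma}

\begin{proof}
Let $H$ generate an isotopy $g_t$ with $g_1=g$, and let $B:=\{-2\le p\le3\}$. Choose a compactly supported function $\chi$ that equals $1$ near $\bigcup_tg_t(B)$, and let $g_{c,t}$ be the flow of $\chi H$. Then $g_{c,t}^{-1}g_t$ is generated by $((1-\chi)H_t)\circ g_{c,t}$, which vanishes on $B$. Any Hamiltonian that vanishes on $B$ is the sum of one supported above $B$ and one supported below $B$. Their flows commute, and give $g_+$ and $g_-$.
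\end{proof}

For $s\in[0,1]$ we have $g\{p\le s\}=g_c\{p\le s\}$. Since $g_c$ preserves area and has compact support, it follows that
\begin{equation}\label{eq:flux}
\bigl|\,g\{p\le s\}\setminus\{p\le s\}\,\bigr|=\bigl|\,\{p\le s\}\setminus g\{p\le s\}\,\bigr|<\infty .
\end{equation}
Therefore
$$
d(g,h):=|gD\setminus hD|
$$
is a left invariant pseudometric on $\Gg$.

A continuous loop in $A$ is \emph{essential} if its winding number is nonzero. Such a loop meets every proper path from one end of $A$ to the other. Thus, if it misses a connected open neighbourhood of the lower end and a connected open neighbourhood of the upper end, these two neighbourhoods are disjoint.

\begin{lemma}\label{le:loop}
Let $g,h\in\Gg$, and let $\ell$ be an essential loop in $gY$.

{\rm(i)} The loop $\ell$ is contained neither in $\{p>1\}$ nor in $\{p<0\}$.

{\rm(ii)} If $\ell\subset hD$ then $d(g,h)\le1$.
\end{lemma}

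\begin{proof}
(i) If $\ell\subset\{p>1\}$ then $\ell$ misses $\{p<1+\varepsilon\}$ for some $\varepsilon>0$. It also misses $g\{p>1\}$. Hence $\{p<1+\varepsilon\}\subset gD$, which contradicts \eqref{eq:flux} for $s=1$. In the same way, $\ell\subset\{p<0\}$ would give $g\{p<0\}\subset\{p\le-\varepsilon\}$, which contradicts \eqref{eq:flux} for $s=0$.

(ii) The loop misses both $g\{p<0\}$ and $h\{p>1\}$. Therefore $g\{p<0\}\subset hD$, so that $gD\setminus hD\subset gY$. But $|gY|=1$.
\end{proof}

\subsection{The twist functions}

A \emph{line} is a smooth embedding $\ga\colon\R\to A$ such that $p(\ga(t))\to\pm\infty$ as $t\to\pm\infty$. Let $\Ss$ be the set of lines. The group $\Gg$ acts on $\Ss$, and we take the vertical line $\al(t):=(0,t)$ as base point.

Given a line $\ga$, let $e(\ga)$ be the first time at which $p=1$, and let $e'(\ga)$ be the last time before $e(\ga)$ at which $p=0$. The restriction of $\ga$ to $[e'(\ga),e(\ga)]$ is an arc in $Y$ that meets $\partial Y$ only at its ends. We denote by $\tau(\ga)\in\R$ the integral of $d\theta$ over this arc. For $g\in\Gg$ we put
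$$
e_g(\ga):=e(g^{-1}\ga),\qquad \tau_g(\ga):=\tau(g^{-1}\ga).
$$
The corresponding subarc of $\ga$ lies in $gY$ and is called the \emph{$g$--arc} of $\ga$. Note that $\tau_{hg}(h\ga)=\tau_g(\ga)$, and that
\begin{equation}\label{eq:before}
\ga(t)\in gD\qquad\text{for all }t\le e_g(\ga).
\end{equation}

\begin{lemma}\label{le:cross}
Let $a,a'$ be the $g$--arcs of the lines $\ga,\ga'$. Choose lifts $\tilde a,\tilde a'$ to the universal cover $\R^2$, and write $\tilde a+k$ for the translate of $\tilde a$ by $(k,0)$. Let $r\ge1$ be an integer.

If $\tau_g(\ga')-\tau_g(\ga)>r$, there are $k\in\Z$ and points $x_1,\dots,x_r$, occurring in this order along $\tilde a'$, such that $x_i\in\tilde a+k+i$. If $\tau_g(\ga')-\tau_g(\ga)<-r$, the same holds with $x_i\in\tilde a+k-i$.
\end{lemma}

\begin{proof}
A lift of $g$ commutes with the deck transformations, and so we may assume that $g=\id$. Suppose that $\tilde a$ runs from $(u_0,0)$ to $(u_1,1)$ and that $\tilde a'$ runs from $(u_0',0)$ to $(u_1',1)$. In the first case the open interval $(u_0'-u_0,\,u_1'-u_1)$ has length greater than $r$, and so contains $r$ consecutive integers $j$. For each such $j$ the arc $\tilde a+j$ divides the strip $\R\times[0,1]$, and $\tilde a'$ starts on its left and ends on its right. Take the first point at which $\tilde a'$ meets $\tilde a+j$. These points occur in the order of increasing $j$, because $\tilde a+j+1$ lies to the right of $\tilde a+j$. The second case is the mirror image of the first.
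\end{proof}

If we follow $a'$ from the image of $x_i$ to that of $x_{i+1}$ and return along $a$, we obtain a loop with winding number $\pm1$. This gives the second of the following statements, while the first is the case $r=1$.

\begin{cor}\label{cor:cross}
{\rm(i)} If $\ga,\ga'$ are disjoint then $|\tau_g(\ga)-\tau_g(\ga')|\le1$ for all $g\in\Gg$.

{\rm(ii)} If $|\tau_g(\ga)-\tau_g(\ga')|>2$ then the union of the $g$--arcs of $\ga$ and $\ga'$ contains an essential loop.
\end{cor}

The next result is the key to the construction.

\begin{prop}\label{prop:first}
Suppose that $d(g,h)>1$. If $e_g(\ga)\le e_h(\ga)$ and $e_g(\ga')\le e_h(\ga')$, then $|\tau_g(\ga)-\tau_g(\ga')|\le2$.
\end{prop}

\begin{proof}
By \eqref{eq:before}, the $g$--arcs of $\ga$ and $\ga'$ lie in $gY\cap hD$. By Lemma~\ref{le:loop}(ii) this set contains no essential loop. Now apply Corollary~\ref{cor:cross}(ii).
\end{proof}

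We next compare the twists of $\al$ with those of its images.

\begin{lemma}\label{le:move}
{\rm(i)} If $k\in\Ham(A)$, there is a finite sequence of lines from $\al$ to $k\al$ in which consecutive lines are disjoint.

{\rm(ii)} If $k\in\Gg$ is the identity on $\{p\le2\}$ or on $\{p\ge-1\}$, then $|\tau_g(k\al)-\tau_g(\al)|\le2$ for all $g\in\Gg$.
\end{lemma}

\begin{proof}
(i) If $k$ changes $\theta$ by less than $\frac12$ at every point, then $\al$ and $k\al$ are both disjoint from the vertical line $\{\theta=\frac12\}$. By subdividing an isotopy, we can write any $k\in\Ham(A)$ as a product $k_1\cdots k_n$ of such elements. We then join $k_1\cdots k_{i-1}\al$ to $k_1\cdots k_i\al$ for each $i$.

(ii) Suppose that $k$ is the identity on $\{p\le2\}$ and that the inequality fails. By Corollary~\ref{cor:cross}(ii) there is an essential loop $\ell$ in $gY\cap(\al\cup k\al)$. The part of $\al\cup k\al$ in $\{p\le2\}$ is a single ray, which ends at $(0,2)$. The loop is not contained in this ray, and so if it meets the ray it passes through $(0,2)$. Collapsing the ray to this point, we obtain an essential loop in $gY\cap\{p\ge2\}$. This contradicts Lemma~\ref{le:loop}(i). The other case is the same, with the ray $\al\cap\{p\ge-1\}$.
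\end{proof}

\subsection{A calculation for shears}

Choose a smooth function $\rho$ with compact support in $(-10,10)$ such that $\rho(p)=p$ on $[0,1]$ and $\int\rho=0$. The shear
$$
T(\theta,p):=(\theta+\rho(p),\,p)
$$
belongs to $\Ham(V)$, and
\begin{equation}\label{eq:T}
TD=D,\qquad \tau(T\ga)=\tau(\ga)+1\quad\text{for all }\ga\in\Ss.
\end{equation}
Outside $Y$ the map $T$ must twist in the negative direction. The next lemma says that no annulus $gY$ can detect this.

\begin{lemma}\label{le:shear}
For all integers $K\ge1$ and all $g\in\Gg$,
$$
-4\le\tau_g(T^K\al)-\tau_g(\al)\le K+4.
$$
\end{lemma}

\begin{proof}
The lifts of $\al$ are the lines $\{\theta=k\}$, $k\in\Z$, while $T^K\al$ lifts to $p\mapsto(K\rho(p),p)$. Suppose that the difference exceeds the integer $r\ge4$ in absolute value. By Lemma~\ref{le:cross} the two $g$--arcs meet at heights $q_1<\dots<q_r$ such that
$$
K\rho(q_{i+1})=K\rho(q_i)\pm1,
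$$
where the sign is that of the difference. For each $i<r$, the parts of the two arcs between the heights $q_i$ and $q_{i+1}$ form an essential loop in $gY$. Lemma~\ref{le:loop}(i), applied to the first and last of these loops, shows that $q_2\ge0$ and $q_{r-1}\le1$. Since $\rho(p)=p$ on $[0,1]$, we obtain
$$
\pm(r-3)=K(q_{r-1}-q_2)\in(0,K].
$$
This is impossible for $r=4$ and the negative sign, and for $r=K+4$ and the positive sign.
\end{proof}

\section{The quasimorphisms}\label{S:qm}

\subsection{Construction}

Let $\si\in\Ham(V)$ take the circle $\{p=1\}$ to the graph $\{p=1+7\sin2\pi\theta\}$. Such a map is obtained by cutting off a Hamiltonian that depends only on $\theta$. Then
$$
d(\id,\si)=7/\pi>2.
$$
There is a constant $c\ge0$ with the following two properties.\medskip

{\bf(C1)} Every line $\ga$ satisfies $|\tau(\ga)|\le c$ or $|\tau_\si(\ga)|\le c$.

{\bf(C2)} $|\tau_g(\si\al)-\tau_g(\al)|\le c$ for all $g\in\Gg$.\medskip

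\noindent Indeed, by Proposition~\ref{prop:first} the function $\tau$ is bounded on the lines with $e\le e_\si$, and $\tau_\si$ is bounded on the others. This gives (C1). Property (C2) follows from Lemma~\ref{le:move}(i) and Corollary~\ref{cor:cross}(i). Neither the statement (C1) nor the sequence of lines in Lemma~\ref{le:move}(i) involves the area form. Hence we may choose $c$ independently of the area form outside $V$.

Call an integer $K$ \emph{large} if $K>5c+16$. Given such $K$, we put
$$
F:=F_K:=T^K\si,\qquad \tau_j:=\tau_{F^j}\quad(j\in\Z).
$$
Because $TD=D$, we have
\begin{equation}\label{eq:far}
d(g,gF)=d(\id,\si)>2\qquad\text{for all }g\in\Gg.
\end{equation}
Applying (C1) to the line $T^{-K}F^{-j}\ga$ and using \eqref{eq:T}, we find that for every line $\ga$ and every $j$
\begin{equation}\label{eq:dich}
|\tau_j(\ga)-K|\le c\qquad\text{or}\qquad|\tau_{j+1}(\ga)|\le c.
\end{equation}
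Define a wall $w=w_K$ by
\begin{align*}
w^-&:=\{\ga:\ |\tau_0(\ga)|\le c,\ |\tau_1(\ga)|\le c\},\\
w^+&:=\{\ga:\ |\tau_0(\ga)-K|\le c,\ |\tau_1(\ga)-K|\le c\}.
\end{align*}
Let $\Ww_K:=\{gw: g\in\Gg\}$, and let $N_K$ be the associated counting function. If $\ga\in gw^-$ and $\ga'\in gw^+$, then
\begin{equation}\label{eq:gap}
\tau_{g'}(\ga')-\tau_{g'}(\ga)\ge K-2c>2\qquad\text{for both }g'=g\text{ and }g'=gF.
\end{equation}

\begin{prop}\label{prop:qm}
The family $\Ww_K$ satisfies {\rm(W1)} and {\rm(W2)} with base point $\al$. Hence
$$
\Phi_K(g):=\lim_{n\to\infty}\frac{N_K(\al,g^n\al)-N_K(g^n\al,\al)}{n}
$$
is a homogeneous quasimorphism on $\Gg$ of defect at most $18$. Moreover $\Phi_K(g)=0$ if $g$ is generated by a Hamiltonian that vanishes on $V$.
\end{prop}

\begin{proof}
Consider two walls $gw$ and $hw$. By \eqref{eq:far} and the triangle inequality, there is $h'\in\{h,hF\}$ with $d(g,h')>1$. Suppose that for each pair of signs $(\varepsilon,\delta)$ there is a line $\ga_{\varepsilon\delta}\in gw^\varepsilon\cap hw^\delta$. By Proposition~\ref{prop:first} and \eqref{eq:gap}, those of the four lines with $e_g\le e_{h'}$ all have the same sign $\varepsilon$. Likewise, those with $e_{h'}\le e_g$ all have the same sign $\delta$. This accounts for at most three of the four pairs of signs, which is a contradiction. Thus (W1) holds.

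By \eqref{eq:gap} and Corollary~\ref{cor:cross}(i), $N_K$ vanishes on pairs of disjoint lines. Write $g=g_cg_+g_-$ as in Lemma~\ref{le:cut}. Then $N_K(\al,g_c\al)$ is finite by Lemma~\ref{le:move}(i) and \eqref{eq:upper}. Further, by Lemma~\ref{le:move}(ii) and \eqref{eq:gap},
$$
N_K(\al,g_\pm\al)=N_K(g_\pm\al,\al)=0.
$$
Now (W2) follows from \eqref{eq:upper} and the invariance of $N_K$. We may therefore apply Proposition~\ref{prop:count} and homogenize.

Finally, if $g$ is generated by a Hamiltonian that vanishes on $V$, then so is $g^n$. We can decompose $g^n$ with trivial first factor, and \eqref{eq:upper} shows that $N_K(\al,g^n\al)$ and $N_K(g^n\al,\al)$ are at most $1$. Hence $\Phi_K(g)=0$.
\end{proof}

\subsection{Calculation of the values}

Fix a large integer $L$. In the next lemma $F:=F_L$, $\tau_j:=\tau_{F^j}$ and $\be_i:=F^i\al$.

\begin{lemma}\label{le:orbit}
{\rm(i)} We have $|\tau_j(\be_i)|\le c$ for $j\ge i$, and $|\tau_j(\be_i)-L|\le c$ for $j<i$.

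{\rm(ii)} For all $g\in\Gg$ and $n\ge0$,
$$
-3c-16\le\tau_g(\be_n)-\tau_g(\be_0)\le3L+3c+16.
$$
\end{lemma}

\begin{proof}
(i) By invariance we may take $i=0$. Then $\tau_0(\al)=0$, while $\tau_{-1}(\al)=\tau(F\al)=L+\tau(\si\al)$ is within $c$ of $L$ by (C2). Since $L>2c$, no number is within $c$ of both $0$ and $L$. Therefore \eqref{eq:dich}, with $L$ in place of $K$, propagates the first estimate to all $j\ge0$ and the second to all $j\le-1$.

(ii) Write $u_i:=\tau_g(\be_i)$. With $g':=F^{-i}g$ we have
$$
u_{i+1}-u_i=\bigl(\tau_{g'}(T^L\si\al)-\tau_{g'}(T^L\al)\bigr)+\bigl(\tau_{g'}(T^L\al)-\tau_{g'}(\al)\bigr).
$$
We estimate the first bracket by applying (C2) to $T^{-L}g'$, and the second by Lemma~\ref{le:shear}. This gives
\begin{equation}\label{eq:step}
-c-4\le u_{i+1}-u_i\le L+c+4.
\end{equation}

We claim that if $0\le k<n$ and $d(g,F^k)>1$, then
\begin{equation}\label{eq:side}
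|u_k-u_0|\le2\qquad\text{or}\qquad|u_n-u_{k+1}|\le2.
\end{equation}
For $i\le k<i'$, part (i) gives $\tau_k(\be_{i'})-\tau_k(\be_i)\ge L-2c>2$. By Proposition~\ref{prop:first}, the lines $\be_i$ and $\be_{i'}$ cannot both satisfy $e_{F^k}\le e_g$. Hence the inequality $e_g\le e_{F^k}$ holds for all of $\be_0,\dots,\be_k$, or else for all of $\be_{k+1},\dots,\be_n$. A second application of Proposition~\ref{prop:first} proves \eqref{eq:side}.

Let $j$ be the largest index in $\{0,\dots,n\}$ with $|u_j-u_0|\le2$. If $j\ge n-2$ then (ii) follows from \eqref{eq:step}. Otherwise, by \eqref{eq:far}, some $k\in\{j+1,j+2\}$ satisfies $d(g,F^k)>1$. The choice of $j$ excludes the first alternative in \eqref{eq:side}, and so $|u_n-u_{k+1}|\le2$. Thus $u_n-u_0$ differs by at most $4$ from $u_{k+1}-u_j$. The latter is a sum of at most three of the differences in \eqref{eq:step}, and (ii) follows.
\end{proof}

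\begin{prop}\label{prop:values}
If $L$ is large then $\Phi_L(F_L)\ge\frac12$, and $\Phi_K(F_L)=0$ for all $K\ge4L$.
\end{prop}

\begin{proof}
We keep the notation of Lemma~\ref{le:orbit}. For every large $K$ we have $K-2c>3c+16$. Comparing \eqref{eq:gap} with the lower bound in Lemma~\ref{le:orbit}(ii), we see that
$$
N_K(\be_n,\be_0)=0\qquad\text{for all }n\ge0.
$$
If $K\ge4L$ then $K-2c>3L+3c+16$, and the upper bound shows that $N_K(\be_0,\be_n)=0$ as well. Hence $\Phi_K(F_L)=0$.

Now let $K=L$ and $w=w_L$. If $\ga\notin F^{2j}w^+$, then $|\tau_i(\ga)-L|>c$ for $i=2j$ or $i=2j+1$. Repeated use of \eqref{eq:dich} gives $|\tau_i(\ga)|\le c$ for all $i\ge2j+2$, so that $\ga\in F^{2j+2}w^-$. Therefore
$$
w,\ F^2w,\ \dots,\ F^{2m-2}w
$$
is a chain. By Lemma~\ref{le:orbit}(i), $\be_0$ lies on the negative side and $\be_{2m}$ on the positive side of each of its walls. Hence $N_L(\be_0,\be_{2m})\ge m$, and so $\Phi_L(F_L)\ge\frac12$.
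\end{proof}

\section{General surfaces}\label{S:proofs}

We need two theorems of Banyaga \cite{Ban}. First, for a connected open surface $U$ the commutator subgroup of $\Ham(U,\om)$ is the kernel of the Calabi homomorphism $f\mapsto\int_0^1\!\int_UH_t\,\om\,dt$. Second, for any open cover of $\Si$, the group $\Ham(\Si,\om)$ is generated by the time-one maps of Hamiltonians that are compactly supported in a member of the cover.\medskip

\noindent{\bf Proof of Theorem~\ref{thm:ann}.}
Multiplying $\om$ by a positive constant does not change the Hamiltonian groups. By the Lagrangian neighbourhood theorem we may therefore assume that a core circle of $U$ has a neighbourhood $\{|p|<11\}\subset U$ on which $\om=d\theta\wedge dp$. This identifies $V$ with a relatively compact subset of $U$. Fix a large integer $L$, put $K_m:=4^mL$, and let
$$
f_m:=F_{K_m}k_m,
$$
where $k_m$ is generated by a Hamiltonian supported in $U\setminus\overline V$ and is chosen so that $f_m$ has Calabi invariant zero. Then $f_m$ lies in the commutator subgroup of $\Ham(U,\om)$. None of these choices involves $\Si$.

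Now let $U$ be essential in $\Si$. Its core generates an infinite cyclic subgroup of $\pi_1(\Si)$. The corresponding covering space $\pi\colon A\to\Si$ is an open annulus, into which $U$ lifts diffeomorphically as an essential annulus. We extend the coordinates on the lift of $\overline V$ to an identification $A=\R/\Z\times\R$. With the form $\pi^*\om$ we are then in the situation of Section~\ref{S:twist}.

The orbits of a loop in $\Ham(\Si,\om)$ are contractible. If $\Si$ is not compact, this holds because some orbit is constant. If $\Si$ is closed of genus at least two, it holds because the class of an orbit is central in $\pi_1(\Si)$. If $\Si$ is a torus, the class of an orbit is proportional to the Poincar\'e dual of the flux, which is zero. Lifting isotopies therefore defines a homomorphism
$$
\Ham(\Si,\om)\to\Gg,\qquad f\mapsto\tilde f.
$$
We set $\phi_m(f):=\Phi_{K_m}(\tilde f)$. By Proposition~\ref{prop:qm} this is a homogeneous quasimorphism of defect at most $18$, and
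\begin{equation}\label{eq:van}
\phi_m(f)=0\quad\text{if $f$ is generated by a Hamiltonian that vanishes on $V$.}
\end{equation}
This proves (ii).

The subset $V$ of $A$ is one component of the preimage of $V\subset\Si$. Hence the lift of $F_K\in\Ham(\Si,\om)$ is the product of $F_K\in\Ham(A)$ with a commuting element of $\Gg$ whose Hamiltonian vanishes on $V$. Since $k_l$ commutes with $F_{K_l}$, it follows that
$$
\phi_m(f_l)=\phi_m(F_{K_l})=\Phi_{K_m}(F_{K_l}).
$$
Thus (i) is a consequence of Proposition~\ref{prop:values}.

To prove (iii), suppose that a finite sum $\phi=\sum a_m\phi_m$ is a homomorphism. Because $\Ham(\Si,\om)$ acts transitively, the images of the nonempty open set $\Si\setminus\overline V$ cover $\Si$. By \eqref{eq:van}, conjugation invariance and Banyaga's second theorem, $\phi$ vanishes on a set of generators. Hence $\phi=0$. If $l$ were the smallest index with $a_l\ne0$, then (i) would give $\phi(f_l)=a_l\phi_l(f_l)\neq0$. So all $a_m$ vanish.\qed\medskip

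\noindent{\bf Proof of Theorem~\ref{thm:main}.}
If $\Si$ is not simply connected then it contains an essential annulus, and Theorem~\ref{thm:ann} applies. Otherwise, by Moser's theorem and its extension to open manifolds \cite{GS}, $(\Si,\om)$ is a round sphere, an open round disc or the standard plane. For the sphere and the disc the result is proved in \cite{GG}.

For the plane we recall the argument of \cite{Ko}. Let $\phi$ be a homogeneous quasimorphism of defect $C$, and let $a,b\in\Ham(\R^2)$. Choose $n$ conjugates $(a_i,b_i)$ of the pair $(a,b)$ that are supported in disjoint discs. Then
$$
n\,|\phi([a,b])|=\Bigl|\phi\Bigl(\prod[a_i,b_i]\Bigr)\Bigr|=\Bigl|\phi\Bigl(\Bigl[\prod a_i,\prod b_i\Bigr]\Bigr)\Bigr|\le C.
$$
Thus $\phi$ vanishes on all commutators, and so $C=0$.\qed\medskip

\noindent{\bf Proof of Corollary~\ref{cor:cl}.}
We have $\phi_1(f^n)\ge n/2$, while $|\phi_1|\le36k$ on a product of $k$ commutators. This proves (i).

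For (ii), let $B$ be an embedded closed disc in $T^*S^1$. Since $B$ is simply connected, the isotopy that translates it along the fibers is generated near the moving disc by a Hamiltonian, which we may cut off. Hence an element of $\Ham(T^*S^1)$ moves $B$ off $\overline U$. By Theorem~\ref{thm:ann}(ii) and conjugation invariance, $\phi_1$ vanishes on every element generated by a Hamiltonian supported in $B$. Therefore $|\phi_1|\le18k$ on a product of $k$ elements of this kind.\qed\medskip

We end by justifying Remark~\ref{rmk:intro}(ii). Here $A=\Si=T^*S^1$, and we choose the coordinate $\theta$ on $A$ to be the standard one outside a compact set. If $k$ is sufficiently $C^0$--close to the identity, then $\al$ and $k\al$ are both disjoint from $\{\theta=\frac12\}$. By \eqref{eq:upper}, the numbers $N_K(\al,k\al)$ and $N_K(k\al,\al)$ are then at most $1$, and so $|\phi_m(k)|\le10$. Now fix $f$ and $n$. For $g$ sufficiently close to $f$ we may apply this to $k=f^{-n}g^n$, and we obtain
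$$
|\phi_m(g)-\phi_m(f)|\le\frac{|\phi_m(f^{-n}g^n)|+18}{n}\le\frac{28}{n}.
$$
Since $n$ is arbitrary, $\phi_m$ is continuous at $f$. This last step is Shtern's criterion for continuity, as used in \cite{EPP}.

\begin{thebibliography}{MVZ}

\bibitem[Ban]{Ban} A Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. 53 (1978) 174--227

\bibitem[Bav]{Bav} C Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. 37 (1991) 109--150

\bibitem[Be]{Be} J Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006) 1523--1578

\bibitem[BBF]{BBF} M Bestvina, K Bromberg, K Fujiwara, \emph{Stable commutator length on mapping class groups}, Ann. Inst. Fourier 66 (2016) 871--898

\bibitem[BHW]{BHW} J Bowden, S Hensel, R Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022) 211--231

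\bibitem[Br]{Br} R Brooks, \emph{Some remarks on bounded cohomology}, from: ``Riemann surfaces and related topics'', Ann. of Math. Stud. 97, Princeton Univ. Press (1981) 53--63

\bibitem[BIP]{BIP} D Burago, S Ivanov, L Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, from: ``Groups of diffeomorphisms'', Adv. Stud. Pure Math. 52 (2008) 221--250

\bibitem[Ca]{Ca} D Calegari, \emph{scl}, MSJ Memoirs 20, Math. Soc. Japan (2009)

\bibitem[En]{En} M Entov, \emph{Quasi-morphisms and quasi-states in symplectic topology}, Proceedings of the ICM, Seoul (2014)

\bibitem[EP]{EP} M Entov, L Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003) 1635--1676

\bibitem[EPP]{EPP} M Entov, L Polterovich, P Py, \emph{On continuity of quasimorphisms for symplectic maps}, from: ``Perspectives in analysis, geometry, and topology'', Progr. Math. 296, Birkh\"auser (2012) 169--197

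\bibitem[FFT]{FFT} T Fern\'os, M Forester, J Tao, \emph{Effective quasimorphisms on right-angled Artin groups}, Ann. Inst. Fourier 69 (2019) 1575--1626

\bibitem[GG]{GG} J-M Gambaudo, \'E Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems 24 (2004) 1591--1617

\bibitem[GS]{GS} R Greene, K Shiohama, \emph{Diffeomorphisms and volume-preserving embeddings of noncompact manifolds}, Trans. Amer. Math. Soc. 255 (1979) 403--414

\bibitem[JW]{JW} Y Jia, R Webb, preprint on hyperbolic graphs and area preserving homeomorphisms of the sphere

\bibitem[Ko]{Ko} D Kotschick, \emph{Stable length in stable groups}, from: ``Groups of diffeomorphisms'', Adv. Stud. Pure Math. 52 (2008) 401--413

\bibitem[MM]{MM} H Masur, Y Minsky, \emph{Geometry of the complex of curves II: hierarchical structure}, Geom. Funct. Anal. 10 (2000) 902--974

\bibitem[MVZ]{MVZ} A Monzner, N Vichery, F Zapolsky, \emph{Partial quasimorphisms and quasistates on cotangent bundles, and symplectic homogenization}, J. Mod. Dyn. 6 (2012) 205--249

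\bibitem[PSZ]{PSZ} H Petyt, D Spriano, A Zalloum, \emph{Hyperbolic models for CAT(0) spaces}, Adv. Math. 450 (2024)

\end{thebibliography}

\end{document}
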